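\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{MainThm}[equation]{Main Theorem}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{KLem}[equation]{Key Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Remind}[equation]{Reminder}
\newtheorem{Cons}[equation]{Construction}
\DeclareMathOperator{\CE}{CE}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\coLie}{coLie}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\cor}{Cor}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Li}{Li}
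\DeclareMathOperator{\Sym}{Sym}
\newcommand{\DATM}{\mathrm{DATM}^{\mathrm{gm}}}
\newcommand{\Db}{\mathrm{D}_{\mathrm b}}
\newcommand{\Hm}{\mathrm{H}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\mot}{\mathrm{M}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Artin-Tate motives and filtered Galois modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Positselski conjectured that Artin-Tate motives with finite coefficients over a field form the derived category of an explicit exact category of filtered Galois modules. We prove this with coefficients~$\bbZ/p^r$ over every field of cohomological dimension at most~$d$, for all primes~$p$ beyond a bound that depends only on~$d$. In particular it holds over every finitely generated field for almost all~$p$. Over an arbitrary field we prove it in any bounded range of weights, again for almost all~$p$. Both results follow from a vanishing theorem for the cohomology of a logarithm motive.
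\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We show that, away from finitely many primes, Artin-Tate motives over the fields of algebraic and arithmetic geometry admit an elementary description by Galois representations.

\subsection*{Motivic result}
Let $F$ be a field with absolute Galois group~$G$, let $p$ be a prime invertible in~$F$, and let $R=\bbZ/p^r$. The category $\DATM(F;R)$ of geometric Artin-Tate motives is the thick subcategory of Voevodsky's motives generated by the $\mot(E)(j)$, for $E/F$ finite separable and $j\in\bbZ$.

Let $\cE(F;R)$ be the category of finite discrete $RG$-modules~$M$ with a finite decreasing filtration such that each $\gr^j(M)\otimes\mu_{p^r}^{\otimes-j}$ is a direct summand of a permutation module. A short exact sequence is admissible if its graded pieces are split exact. Positselski~\cite{Pos11} constructs a triangulated functor
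\[
\mathrm{pos}\colon\Db(\cE(F;R))\longrightarrow\DATM(F;R),
\]
and his \emph{silly filtration conjecture} predicts that it is an equivalence. This is the counterpart, for Artin-Tate motives with finite coefficients, of the $K(\pi,1)$-conjecture of Beilinson and Bloch--Kriz.

\begin{MainThm}[Theorem~\ref{Thm:equivalence}]
\label{Thm:main}
For every $d\ge1$ there is an integer $p(d)$ with the following property. If $p>p(d)$ is a prime and $F$ is a field of characteristic different from~$p$ with $\cd_p(F)\le d$, then for all $r\ge 1$ we have an equivalence
\[
\mathrm{pos}\colon\Db(\cE(F;\bbZ/p^r))\overset{\sim}{\longrightarrow}\DATM(F;\bbZ/p^r).
\]
\end{MainThm}

\begin{Cor}[Corollary~\ref{Cor:fg}]
Let $F$ be finitely generated over its prime field, or over an algebraically closed, real closed or local field. Then $\mathrm{pos}$ is an equivalence for all but finitely many~$p$.
\end{Cor}

No hypothesis on~$F$ is needed if we bound the weights instead. Write $\cE_{[0,n]}\subset\cE(F;R)$ for the modules with $\gr^j=0$ outside $0\le j\le n$.

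\begin{Thm}[Theorem~\ref{Thm:equivalence}]
\label{Thm:range}
For every $n$ there is an integer $p_0(n)$ such that, for all primes $p>p_0(n)$, all fields~$F$ of characteristic different from~$p$, all $X,Y\in\cE_{[0,n]}$ and all~$i$,
\[
\Ext^i_{\cE_{[0,n]}}(X,Y)\overset{\sim}{\longrightarrow}\Hom_{\DATM(F;R)}(X,Y[i]).
\]
\end{Thm}

\subsection*{Earlier work}
The problem of describing motives with finite coefficients through the Galois group goes back to Beilinson~\cite[5.10.D]{Bei87}. For $F$ real closed and $R=\bbZ/2$, the equivalence $\mathrm{pos}$ is the bridge to modular representation theory by which Balmer and Gallauer~\cite{BG22} compute the spectrum of real Artin-Tate motives. They raise the question of other base fields; see~\cite{SS26} for recent work on the spectra. Our concern is the category itself.

In the presence of roots of unity, Positselski showed that his conjecture amounts to a Koszul property of Galois cohomology. Koszulity of $\Hm^*(G,\bbZ/p)$ is known for local and global fields~\cite{Pos14} and for Galois groups of elementary type~\cite{MPQT21}. By the preprint~\cite{ETC26}, the latter include all finitely generated maximal pro-$p$ Galois groups. Those proofs use an explicit knowledge of the cohomology ring, which is not available in higher dimension.

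We do not prove the whole conjecture. Small primes remain open, and our bounds are not explicit. Positselski also formulates a finer version, with only the Artin motives split by a fixed Galois extension. We treat the version with all Artin motives, which is the one used in~\cite{BG22}.

\subsection*{Proof outline}
Part~\ref{part:I} concerns $p$-special fields, those whose absolute Galois group is a pro-$p$ group. Over them, all polynomials of degree less than~$p$ split. We show that, in weights small compared to~$p$, the Lie coalgebra Koszul dual to Galois cohomology is spanned by multiple polylogarithms and is cofree modulo weight one. These are mod-$p$ forms of conjectures of Goncharov~\cite{Gon95}.

There are two inputs. One is the description of polylogarithms on a torus by the Steinberg module, due to Charlton, Radchenko and Rudenko~\cite{CRR25}; the idea of extracting roots to prescribe a cobracket appears in depth two in~\cite{CGRR24}. The other is the connectivity of Rognes' rank filtration~\cite{Rog92}, proved by Galatius, Kupers and Randal-Williams~\cite{GKRW25}. The link between that filtration and polylogarithms is due to Kupers, Rudenko and Sierra~\cite{KRS26a}, who apply it to rational Tate motives over number fields in~\cite{KRS26b}.

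In Part~\ref{part:II} we build from all Kummer extensions a motive $\Log^c$, modeled on the logarithm sheaf of Beilinson and Deligne. Brauer quotients convert Part~\ref{part:I} into the vanishing of its cohomology in degrees at least two, in bounded weights. If $\cd_p(F)\le d$, then $\Log^{2d}$ has no cohomology at all in weights at least~$3d$. So bounded weights are enough.

\section{Background and notation}

We write $k=\bbZ/p$. Degrees are cohomological unless stated otherwise, and tensor products of complexes are derived. We use the norm residue theorem and the Beilinson--Lichtenbaum comparison~\cite{Voe11} throughout.

\begin{Remind}
\label{Rmd:algebras}
A \emph{graded algebra} is an $E_\infty$-algebra $B=\bigoplus_{j\ge0}B_j$ with $B_0=\unit$, in complexes over~$k$ or in another presentable $k$-linear stable tensor category. We call $j$ the \emph{weight}. We only use weights less than~$p$. There, free algebras are symmetric algebras and the homotopy theory is as in characteristic zero. Set
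\[
\Kos(B)=B\otimes_{\Sym(B_1)}\unit .
\]
For $B$ in complexes, let $L(B)$ denote the derived indecomposables. A map $B\to B'$ gives a triangle $L(B)\to L(B')\to L(B'\otimes_Bk)$. If $L(B)$ is in degrees~$\le0$, so is~$B$. A $B$-module $M$ in non-negative weights is built from free modules on $M\otimes_Bk$. Hence, for any other such module~$M'$:
\begin{equation}
\label{eq:cells}
\begin{gathered}
\text{if $M\otimes_Bk$ is in degrees $\le a$ and $M'$ is in degrees $\le b$,}\\
\text{then $M\otimes_BM'$ is in degrees $\le a+b$.}
\end{gathered}
\end{equation}
\end{Remind}

\begin{Remind}
\label{Rmd:koszul}
We view an ordinary connected graded-commutative algebra~$A$ as a graded algebra with $A_j$ in degree~$j$. Then $L(A)$ is in degrees~$\ge1$. The space $\cL(A)=\Hm^1L(A)$ is the largest subcoalgebra of the cofree Lie coalgebra $\coLie(A_1)$ whose weight-two part is killed by $\Lambda^2A_1\to A_2$.

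Write $\CE(\cL)=\Lambda^\bullet\cL$ for the Chevalley--Eilenberg complex of a Lie coalgebra, and $\bar\cL=\cL/\cL_1$. Suppose that $L(A)$ is concentrated in degree one in weights less than~$m$, where $m\ge2$. Then $\CE(\cL(A)_{<m})\to A$ is an equivalence in those weights, and its cone in weight~$m$ is $L_m(A)$. Killing weight one, we get a triangle
\begin{equation}
\label{eq:triangle}
\CE(\bar\cL(A)_{<m})_m\to\Kos(A)_m\to L_m(A),
\end{equation}
whose connecting map on $\Hm^1$ is the cobracket.
\end{Remind}

\begin{Not}
We set $A(F)=K^{\mathrm M}_*(F)/p$ and $\cL(F)=\cL(A(F))$. A \emph{split line} is a curve $X=\mathbb A^1_F\smallsetminus S$ with $S\subset F$ finite. For such~$X$ we set
\[
A(X)=\bigoplus\nolimits_j\Hm^j(X,k(j))=A(F)\oplus\bigoplus\nolimits_{a\in S}A(F)\{t-a\}
\]
and $\cL(X)=\cL(A(X))$. We allow infinite~$S$ by passing to the colimit.
\end{Not}

\part{Galois cohomology of $p$-special fields}
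\label{part:I}

In this part we fix an integer~$n$. All statements about graded objects are made \emph{in weights at most~$n$}. The prime~$p$ is \emph{large}, meaning larger than a bound that depends only on~$n$ and that we increase finitely many times. Unless stated otherwise, $F$ is a $p$-special field of characteristic zero.

\section{Correlators and the Steinberg module}

\begin{Remind}
\label{Rmd:cor}
Goncharov's \emph{correlators} $\cor(z_0,\dots,z_m)\in\coLie_m(F^\times/p)$, for $z_i\in F$, are defined as follows; see~\cite{CMRR24}. In weight one, $\cor(z_0,z_1)=\{z_0-z_1\}$, read as zero if $z_0=z_1$. In higher weights they are determined by
\begin{equation}
\label{eq:cobracket}
\delta\cor(z_0,\dots,z_m)=\sum_{i\in\bbZ/(m+1)}\ \sum_{j=1}^{m-1}\cor(z_i,\dots,z_{i+j})\wedge\cor(z_i,z_{i+j+1},\dots,z_{i+m}).
\end{equation}
By the Steinberg relation they span a subcoalgebra $\cP(F)\subseteq\cL(F)$. The same formulas define elements of $\cL(X)$ when the $z_i$ are polynomials whose differences are zero or invertible on the split line~$X$. They also make sense in $\coLie(K^\times\otimes\bbQ)$, for any field~$K$.

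A rational identity between correlators, or between wedge products of correlators, involves only a finitely generated subgroup of~$K^\times$. It therefore holds modulo all but finitely many primes. Applying this to generic arguments, with each pattern of coincidences, we may assume the standard relations of~\cite{CMRR24}: correlators are cyclically symmetric, satisfy the shuffle relations in $z_1,\dots,z_m$, and are affine invariant for $m\ge2$.
\end{Remind}

\begin{Lem}
\label{Lem:specialize}
Let $K$ be a discretely valued field with residue field~$\kappa$, and let $s\colon K^\times\to\kappa^\times$ be the specialization defined by a uniformizer. If the $z_i$ are integral and not all congruent, then $s\cor(z_0,\dots,z_m)=\cor(\bar z_0,\dots,\bar z_m)$. For $m\ge2$, every correlator specializes to some correlator.
\end{Lem}

\begin{proof}
We use induction on~$m$. A block $z_a,\dots,z_b$ of congruent arguments occurs as a factor in two terms of~\eqref{eq:cobracket}, with opposite signs, according as the other factor contains $z_a$ or~$z_b$. These terms cancel after applying~$s$. The remaining terms specialize as claimed. The last assertion follows by affine invariance.
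\end{proof}

\begin{Lem}
\label{Lem:line}
Let $X=\mathbb A^1_F\smallsetminus S$ be a split line. Then $A(X)\otimes_{A(F)}k$ is in degrees~$\le1$, and $\cL_m(X)$ is spanned by $\cL_m(F)$ and the $\cor(t,a_1,\dots,a_m)$ with $a_i\in S$. If $L(A(F))$ is concentrated in degree one, so is $L(A(X))$.
\end{Lem}

\begin{proof}
The algebra $A(X)\otimes_{A(F)}k$ is the square-zero extension of~$k$ by $k^{(S)}[-1]$ in weight one. So we have a triangle $L(A(F))\to L(A(X))\to\coLie(k^{(S)})[-1]$. By~\eqref{eq:cobracket}, $\cor(t,a_1,\dots,a_m)$ maps to the word $a_1\cdots a_m$.
\end{proof}

The goal of this section is the following.

\begin{Prop}
\label{Prop:cofree}
We have $\Hm^i\CE(\bar\cP(F))=0$ for $i\ge2$.
\end{Prop}

We first prove a universal version, with rational coefficients.

\begin{Remind}
\label{Rmd:steinberg}
Consider functors from finite-dimensional $\bbQ$-vector spaces and isomorphisms to $\bbQ$-vector spaces, with the tensor product
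\[
(M\otimes M')(V)=\bigoplus\nolimits_{V=W\oplus W'}M(W)\otimes M'(W').
\]
The Steinberg modules $\St(V)$, placed in degree $\dim V$, form a commutative algebra in this category. It is Koszul, by work of Miller--Nagpal--Patzt and Miller--Patzt--Wilson; see~\cite[\S\,1.2]{CRR25}. Its dual Hopf algebra is $V\mapsto\St(V)\otimes\St(V)$, and the indecomposables of the latter form a Lie coalgebra $\St^\infty$ with $\CE(\St^\infty)\simeq\St$.

Since $\Sym$ turns sums into tensor products, $\cC(V)=\St^\infty(V)\otimes\Sym(V)$ is a Lie coalgebra with $\CE(\cC)(V)\simeq\St(V)\otimes\Sym(V)$. We give $\St^\infty(V)\otimes\Sym^a(V)$ \emph{depth} $\dim V$ and \emph{weight} $\dim V+a$. Let $\cC^+=\cC/\St^\infty$ be the quotient consisting of the terms with $a\ge1$.
\end{Remind}

\begin{Lem}
\label{Lem:steinberg}
We have $\Hm^2\CE(\cC^+)=0$.
\end{Lem}

\begin{proof}
We have $\CE(\cC^+)\simeq\CE(\cC)\otimes_{\St}\unit$. So it suffices to show, for $a\ge1$, that the $\St$-module $W\mapsto\St(W)\otimes\Sym^a(W)$ has derived indecomposables in degrees~$\le1$. We may forget the group actions and work with the subspaces of a fixed~$V$.

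Any functor $\Phi$ on the poset of subspaces of~$V$ gives a module $W\mapsto\St(W)\otimes\Phi(W)$. If $\Phi$ is the projective functor generated at~$U$, this module is free on $\St(U)$, by Reeder's isomorphism~\cite{Ree91}
\[
\bigoplus\nolimits_{W=U\oplus W'}\St(U)\otimes\St(W')\cong\St(W).
\]
It is thus enough to show that the minimal resolution of $\Phi_a=\Sym^a$ has generators at~$U$ only in homological degrees $\ge u-1$, where $u=\dim U$. We may assume $u\ge2$.

These generators are the homology of the cone of $\operatorname{hocolim}_{W\subsetneq U}\Phi_a(W)\to\Phi_a(U)$. For a finite set~$\cA$ of hyperplanes of~$U$, let $C(\cA,\Phi)$ be the total cofiber of the cube $J\mapsto\Phi(\bigcap_{H\in J}H)$, for $J\subseteq\cA$. Our cone is the filtered colimit of the $C(\cA,\Phi_a)$.

Set $\Phi_0(W)=\bbQ$ for $W\ne0$ and $\Phi_0(0)=0$. Let $H$ be a hyperplane containing no non-zero intersection of members of~$\cA$. On those intersections, contraction with an equation of~$H$ identifies $\Phi_a(W)/\Phi_a(W\cap H)$ with $\Phi_{a-1}(W)$. So
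\[
C(\cA\cup\{H\},\Phi_a)\simeq C(\cA,\Phi_{a-1}).
\]
Enlarge $\cA$ so that its intersection is zero, and then add $a$ general hyperplanes. The resulting complex is equivalent to $C(\cA,\Phi_0)$. This is the reduced chain complex, shifted by one, of the non-spanning subsets in a matroid of rank~$u$. By Folkman's theorem~\cite{Fol66}, its homology is in degree $u-1$.
\end{proof}

\begin{Remind}
\label{Rmd:toric}
We recall how $\cC$ describes polylogarithms. We work in the Lie coalgebra of formal multiple polylogarithms~\cite{CMRR24} over the field $K=\overline\bbQ(x_1^{1/\infty},\dots,x_d^{1/\infty})$. It maps to $\coLie(K^\times\otimes\bbQ)$, compatibly with correlators. Up to sign and a correlator with fewer non-zero arguments, $\Li_{n_1,\dots,n_d}(x_1,\dots,x_d)$ equals
\begin{equation}
\label{eq:Li}
\cor(1,0^{n_1-1},x_1,0^{n_2-1},x_1x_2,\dots,0^{n_d-1},x_1\cdots x_d),
\end{equation}
where $0^e$ denotes $e$ zeros. A \emph{toric sum} is a rational linear combination of push-forwards of the $\Li_{n_1,\dots,n_d}$ along isogenies of $\mathbb G_{\mathrm m}^d$, push-forward meaning summation over the fibers. A \emph{toric $2$-sum} is formed in the same way from the products $\Li(x_1,\dots,x_e)\wedge\Li(x_{e+1},\dots,x_d)$.

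By~\cite[Theorem~2]{CRR25}, the truncated symbol identifies such push-forwards in the Hopf algebra of polylogarithms, modulo lower depth and the $\log x_i$, with $\St(\bbQ^d)^{\otimes2}\otimes\Sym(\bbQ^d)$. This identification is $\GL_d(\bbQ)$-equivariant. The truncated symbol is the maximally iterated coproduct, so it turns products into shuffles and coproducts into deconcatenation. Passing to indecomposables, we obtain:
\begin{enumerate}
\item[(i)] Every element of $\cC(\bbQ^d)$ is represented by a toric sum. A toric sum representing zero is a combination of polylogarithms of depth $<d$ whose arguments are fractional monomials times roots of unity.
\item[(ii)] The same holds for $(\Lambda^2\cC)(\bbQ^d)$ and toric $2$-sums, using total depth. This follows from~(i), as $(\cC\otimes\cC)(\bbQ^d)$ is induced from the groups $\GL_e\times\GL_{d-e}$.
\item[(iii)] The cobracket of a toric sum is a toric $2$-sum representing its cobracket in~$\cC$, plus terms of lower depth as in~(ii) and terms with a factor $\log x_i$.
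\end{enumerate}
\end{Remind}

\begin{proof}[Proof of Proposition~\ref{Prop:cofree}]
Let $D_d\subseteq\bar\cP(F)$ be spanned by the correlators with at most $d+1$ non-zero arguments. By~\eqref{eq:cobracket}, this is a filtration of Lie coalgebras with $D_0=0$. The shuffle relations let us remove the zeros between two given consecutive non-zero arguments. So $\gr^D_d$ is spanned by the values of~\eqref{eq:Li} at points of $(F^\times)^d$. Translating one argument to zero shows that
\begin{equation}
\label{eq:drop}
\text{every element of weight $m\ge2$ lies in $D_{m-1}$.}
\end{equation}
We shall exhibit $\gr^D\bar\cP(F)$ as a quotient of a cofree Lie coalgebra.

Choose a set $I$ of homogeneous generators of the primitives of~$\cC^+$, and let $P_I$ be the free object on~$I$ in the category of Reminder~\ref{Rmd:steinberg}. Each $\coLie_s(P_I)$ is projective. By Lemma~\ref{Lem:steinberg} and induction on~$s$, the map $P_I\to\cC^+$ extends to a map of Lie coalgebras $\phi\colon\coLie(P_I)\to\cC^+$. It is onto, because it is onto on the graded pieces of the coradical filtration. Choose a finite subset $I_0\subset I$ such that $\phi(\coLie(P_{I_0}))$ contains the classes of all $\Li_{n_1,\dots,n_d}$ with $d<\sum n_i\le n$.

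For each word $w$ in~$I_0$ of weight at most~$n$, choose a toric sum $\Lambda_w$ representing $\phi(w)$. It has one block of variables for each letter. We have finitely many identities in $\cC^+$ and $\Lambda^2\cC^+$:
\begin{enumerate}
\item[(a)] the shuffle relations between the $\Lambda_w$;
\item[(b)] $\delta\Lambda_w=\sum_{w=w'w''}\Lambda_{w'}\wedge\Lambda_{w''}$;
\item[(c)] expressions of the above $\Li_{n_1,\dots,n_d}$ by push-forwards of the~$\Lambda_w$.
\end{enumerate}
By Reminder~\ref{Rmd:toric}, they give identities between correlators over a single field $\bbQ(\mu_N)(x_1^{1/N},\dots,x_n^{1/N})$, with error terms. Each error term has lower depth, or has a factor of weight one, or has a factor whose weight equals its depth. These choices depend only on~$n$. So for large~$p$ the identities hold modulo~$p$, the field $F$ contains~$\mu_N$, and all its elements are $N$-th powers.

We now specialize the variables $x_i^{1/N}$, one at a time, to elements of~$F^\times$. By Lemma~\ref{Lem:specialize}, a correlator with a zero argument specializes to its value at that point. The other correlators of weight at least two specialize to correlators, and are covered by~\eqref{eq:drop}. Hence all error terms vanish in $\gr^D\bar\cP(F)$ or in its exterior square.

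Let $P(F)$ be the $k$-vector space with basis the pairs $(i,x)$, where $i\in I_0$ has depth~$d$ and $x\in(F^\times)^d$. By (a) and~(b), the rule
\[
(i_1,x^{(1)})\cdots(i_s,x^{(s)})\longmapsto\Lambda_{i_1\cdots i_s}(x^{(1)},\dots,x^{(s)})
\]
defines a map of Lie coalgebras $\coLie(P(F))\to\gr^D\bar\cP(F)$. It is onto by (c) and~\eqref{eq:drop}.

For a finite-dimensional graded subspace $P'\subset P(F)$, the image of $\coLie(P')$ is dual, in weights at most~$n$, to a subalgebra of a free Lie algebra. Such a subalgebra is free by the Shirshov--Witt theorem. So this image has no cohomology in degrees~$\ge2$. The same follows for $\gr^D\bar\cP(F)$ by taking the union, and then for $\bar\cP(F)$.
\end{proof}

\section{The rank filtration}

We now use algebraic $K$-theory to control the second map in~\eqref{eq:triangle}. Fix $2\le m\le n$.

\begin{KLem}
\label{Lem:key}
Suppose that $\Kos(A(F))$ is in degrees $\le1$ in weights less than~$m$. Then the map
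\[
\Hm^i\Kos(A(F))_m\to\Hm^iL_m(A(F))
\]
is zero for $i\ge2$ and has image in $\cP_m(F)$ for $i=1$.
\end{KLem}

In this section spectra are localized at~$p$. We use presheaves on the category of stacks $Y\times B(\prod_i\GL_{r_i})$, with $Y$ a connected smooth affine $F$-scheme. Cohomology theories are extended from schemes to these stacks by right Kan extension.

\begin{Cons}
\label{Cons:ch}
The $K$-theory of smooth $F$-schemes has a multiplicative filtration with $\gr^j=\bbZ(j)[2j]$. The Adams operation $\psi=\psi^2$ is a filtered $E_\infty$-automorphism acting on $\gr^j$ by~$2^j$. See~\cite{Lev08}, \cite{BEM25} and~\cite[Appendix~B]{EM23}.

Put $D=2n+1$ and assume $p>2^D$. Suppose that $\psi$ acts on two presheaves of spectra by $2^i$ and~$2^j$, up to homotopy, where $i\ne j$ lie in $[0,D]$. Then both $\psi-2^i$ and $\psi-2^j$ act nilpotently on the spectrum of equivariant maps between them, which therefore vanishes. So $\gr$ is fully faithful on the tensor category of filtrations of length~$D$ with such an automorphism. It follows that $K/\Fil^{D+1}$ is multiplicatively equivalent to its associated graded. Reducing modulo~$p$, we get a map of presheaves of $E_\infty$-rings
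\[
\mathrm{ch}\colon K\to\hat H=\bigoplus\nolimits_{j\le D}H_j[2j].
\]
Here $H(Y)$ is a graded algebra whose cohomology is the motivic cohomology of~$Y$ modulo~$p$. Since $\Fil^{D+1}K(F)$ is $(D+1)$-connective and $p$ is large, $k\otimes K(F)\to\hat H(F)$ is an isomorphism on $\pi_{\le2n}$.

Let $V=F^\times/p$, and let $\Lambda=\Sym(V[-1])\to H(F)$ be the natural map. Form $\hat\Lambda\to\hat H(F)$ by the same shifts and truncation. Choose a free abelian group $\Theta\to F^\times$ with $\Theta/p\cong V$. The group $B\Theta$ acts on~$K$ by tensoring with constant line bundles. Its group algebra $k[B\Theta]$ agrees with the free algebra on $V[1]$ in homotopical degrees less than~$p$, while $\hat\Lambda$ and $\hat H(F)$ are $2D$-truncated. So $k[B\Theta]\to\hat H(F)$ factors through a map $k[B\Theta]\to\hat\Lambda$, which is an isomorphism on $\pi_{\le D}$. We obtain a commutative square
\begin{equation}
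\label{eq:square}
\begin{array}{ccc}
(k\otimes K(F))_{hB\Theta}&\longrightarrow&\hat H(F)\otimes_{\hat\Lambda}k\\
{\scriptstyle\mathrm{rank}}\big\downarrow&&\big\downarrow\\
(k\otimes\bbZ)_{hB\Theta}&\longrightarrow&k\otimes_{\hat\Lambda}k
\end{array}
\end{equation}
whose rows are isomorphisms on $\pi_{\le2n}$.

Finally, let $T(Y)=L_m(H(Y))[2m]=L_m(H(Y)\otimes_\Lambda k)[2m]$. Projecting $\hat H\otimes_{\hat\Lambda}k$ to weight~$m$ and then to the indecomposables gives a map $K\to T$. It is $B\Theta$-equivariant for the trivial action on~$T$.
\end{Cons}

\begin{Remind}
\label{Rmd:rank}
Let $\cK$ be the presheaf of spectra attached by Segal's construction to $\coprod_rB\GL_r$. It maps to~$K$, by an equivalence over~$F$. Its $s$-th space is the realization of a simplicial object whose terms are disjoint unions of stacks $B(\prod_i\GL_{r_i})$. Imposing $\sum r_i\le r$ defines a $B\Theta$-equivariant filtration~$\cK_r$. Replacing each stack by a point gives a map $\cK_r\to\Sp^r$ to the $r$-th symmetric power of the sphere spectrum. For $1\le r<p$, the latter is the sphere spectrum itself.

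The homology of $\gr_r\cK$ is the $E_\infty$-homology of $\coprod B\GL$ in rank~$r$, computed by iterated bar constructions. Over any infinite field, it vanishes in degrees less than $2r-2$. In degree $2r-2$, for $r\ge2$, it is $\bbZ/\ell$ if $r$ is a power of a prime~$\ell$ and zero otherwise~\cite[Theorems~A and~B]{GKRW25}. So $(\cK/\cK_{m-1})(F)$ is $(2m-1)$-connective, and its homology in degree $2m-1$ comes from $\gr_m\cK(F)$.
\end{Remind}

\begin{Lem}
\label{Lem:gamma}
There are maps $\gamma_Y\colon\Hm_{2m-1}(\gr_m\cK(Y);k)\to\cL_m(Y)$, natural for $Y$ ranging over $\operatorname{Spec}F$ and the split lines, such that
\[
\Hm^i(H(F)\otimes_\Lambda k)_m\to\Hm^iL_m(A(F))
\]
is zero for $i\ge2$ and lands in the image of $\gamma_F$ for $i=1$.
\end{Lem}

\begin{proof}
If $\sum r_i<m$, the algebra $H(B\prod\GL_{r_i})$ is free over $H(F)$ on Chern classes of weights less than~$m$. Hence $T(F)\to T(B\prod\GL_{r_i})$ is an equivalence. By the Yoneda lemma and passage to colimits, $\cK_{m-1}\to\Sp^{m-1}$ induces an equivalence on spectra of maps to~$T$, and so also on equivariant maps. Thus $\cK\to T$ extends equivariantly over the push-out
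\[
\cK'=\cK\sqcup_{\cK_{m-1}}\Sp^{m-1}.
\]
Let $\cK''$ be the fiber of the rank map $\cK'\to\bbZ$. The fiber of $\cK''\to\cK/\cK_{m-1}$ is that of $\Sp^{m-1}\to\bbZ$, which is constant and $(2p-3)$-connective. As $p$ is large and $T(F)$ is $3m$-truncated, $\cK''\to T$ factors uniquely through $\cK/\cK_{m-1}$. We define $\gamma_Y$ by restricting to $\gr_m\cK$ and composing with the map induced by the truncation $H(Y)\to A(Y)$.

Now take $x\in\Hm^i(H(F)\otimes_\Lambda k)_m$ with $i\ge1$. By~\eqref{eq:square}, it defines a class in $\pi_{2m-i}(k\otimes\cK(F))_{hB\Theta}$. The weight-$m$ part of $k\otimes_{\hat\Lambda}k$ is in homotopical degree~$2m$, so the rank map kills this class. Its image in $(k\otimes\cK'(F))_{hB\Theta}$ therefore lifts to $\pi_{2m-i}(k\otimes\cK''(F))_{hB\Theta}$. By Reminder~\ref{Rmd:rank}, this group vanishes for $i\ge2$, and is a quotient of $\Hm_{2m-1}(\gr_m\cK(F);k)$ for $i=1$.
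\end{proof}

\begin{Lem}
\label{Lem:bottom}
The image of $\gamma_F$ lies in $\cP_m(F)$.
\end{Lem}

\begin{proof}
We parametrize cycles by rational varieties that do not depend on $p$ or~$F$.

\emph{An algebraic model.} Fix $s=2n+3$. In degrees $\le2n$, the homology of $\gr_m\cK$ is the shifted reduced homology of its $s$-th space. Over a field, this space is the pointed homotopy orbit space for $\GL_m$ of a simplicial set. The non-base $q$-simplices of that set are the direct sum decompositions of the standard representation indexed by the non-base $q$-simplices of~$S^s$. Using the homogeneous bar resolution, we get a complex
\[
C_e(Y)=\bigoplus\nolimits_{|\sigma|=e}\bbZ[U_\sigma(Y)],\qquad U_\sigma=(\GL_m^{q'+1}\times\GL_m/L_\sigma)/\GL_m,
\]
where $e=q+q'-s$ and $L_\sigma$ is a split Levi subgroup. It maps naturally to the chains of $\gr_m\cK(Y)$, and over a field it computes their homology in degrees~$\le2n$. There are finitely many~$\sigma$ in each degree. The $U_\sigma$ are rational varieties over~$\bbQ$, and the differential is a signed sum of surjective morphisms, the \emph{faces}. Replacing every $U_\sigma$ by a point gives a complex $C^0$ computing the shifted reduced homology of $S^{sm}/\Sigma_m$. In particular $\Hm_{2m-1}(C^0\otimes k)=0$.

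\emph{Universal cycles.} Over every field of characteristic zero, $C\otimes\bbQ$ is exact in degrees $\le2m-2$, by Reminder~\ref{Rmd:rank}. Let $\eta_\sigma$ be the generic point of~$U_\sigma$. By induction on $|\sigma|\le2m-2$, choose rational chains $h(\eta_\sigma)$ over the field $\bbQ(U_\sigma)$ with
\[
\partial h(\eta_\sigma)=\eta_\sigma-h(\partial\eta_\sigma).
\]
The last term is defined by pull-back along the faces, which are dominant. For $|\sigma|=2m-1$, the chain $\xi_\sigma=\eta_\sigma-h(\partial\eta_\sigma)$ is a cycle.

Spread these finitely many chains out to dense affine opens $U'_\sigma\subseteq U_\sigma$. Shrinking in order of increasing degree, we may assume that the faces respect these opens and that each $U'_\sigma$ is the complement of a hypersurface in an affine space. We take $p$ larger than all the denominators and all the degrees of these hypersurfaces. A cycle $z=\sum c_u[u]$ in $C_{2m-1}(F)\otimes k$ that is supported on the $U'_\sigma(F)$ satisfies
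\begin{equation}
\label{eq:cycle}
z=z-h(\partial z)=\sum c_u\,\xi_{\sigma(u)}(u).
\end{equation}

\emph{Moving cycles.} Every cycle is homologous to one with such support. Indeed, for $v_0,v_1,\ldots\in\GL_m(F)$, consider the perturbed barycentric subdivision
\[
(g_0,\dots,g_{q'})\mapsto\sum_{\pi\in\Sigma_{q'+1}}\operatorname{sgn}(\pi)\,(g_{\pi_0}v_0,\dots,g_{\pi_{q'}}v_{q'}),\qquad\pi_j=\max_{i\le j}\pi(i).
\]
This is an equivariant self-map of the bar resolution lifting the identity of~$\bbZ$. So it is equivariantly homotopic to the identity. For general~$v_j$, it moves a given cycle into the~$U'_\sigma$.

\emph{Conclusion.} The line through two points of $U'_\sigma(F)$ meets $U'_\sigma$ in a split line~$X$, because $F$ is $p$-special. Apply Lemma~\ref{Lem:line} to $\gamma_X(\xi_\sigma)$. It shows that the class
\[
c(\sigma)=\gamma_F(\xi_\sigma(u))\in\cL_m(F)/\cP_m(F)
\]
does not depend on $u\in U'_\sigma(F)$. Applying~\eqref{eq:cycle} to the boundary of a general point of $U_\tau(F)$, for $|\tau|=2m$, we see that $c$ is a cocycle on~$C^0$. By~\eqref{eq:cycle} again, the class of $\gamma_F(z)$ is the value of~$c$ on the image of~$z$ in $C^0\otimes k$. That image is a boundary, so the value is zero.
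\end{proof}

\begin{proof}[Proof of Key Lemma~\ref{Lem:key}]
The field $F$ contains~$\mu_p$, and $A(F)$ is the cone of the Bott element acting on $H(F)$. So we have triangles
\[
(H(F)\otimes_\Lambda k)_{j-1}\to(H(F)\otimes_\Lambda k)_j\to\Kos(A(F))_j.
\]
The hypothesis implies that $(H(F)\otimes_\Lambda k)_{m-1}$ is in degrees~$\le1$. For $j=m$, the second map is therefore onto on $\Hm^i$ for all $i\ge1$. We conclude by Lemmas~\ref{Lem:gamma} and~\ref{Lem:bottom}.
\end{proof}

\section{Main Galois-theoretic result}

\begin{Prop}
\label{Prop:special}
The complex $L(A(F))$ is concentrated in degree one, we have $\cL(F)=\cP(F)$, and $\Kos(A(F))$ is in degrees~$\le1$.
\end{Prop}

\begin{proof}
This is clear in weight one. Assume it in weights less than~$m$, and let $Z$ be the first term of~\eqref{eq:triangle}. It is the part of $\CE(\bar\cP(F))_m$ in degrees~$\ge2$. By Proposition~\ref{Prop:cofree}, $\Hm^iZ=0$ for $i\ge3$, and $\delta\colon\cP_m(F)\to\Hm^2Z$ is onto. Consider the long exact sequence
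\[
\Hm^iZ\to\Hm^i\Kos(A(F))_m\to\Hm^iL_m(A(F))\to\Hm^{i+1}Z.
\]
For $i\ge2$, the first map is zero, the second is zero by Key Lemma~\ref{Lem:key}, and the last group vanishes. So both middle groups vanish. For $i=1$, we see that $\cL_m(F)$ is the sum of $\cP_m(F)$ and the image of $\Hm^1\Kos(A(F))_m$. That image lies in $\cP_m(F)$ by the Key Lemma.
\end{proof}

The next theorem is all we retain from Part~\ref{part:I}. It is a derived form of the lemma of Bass and Tate~\cite{BT73} on the Milnor ring of an extension of degree~$p$.

\begin{Thm}
\label{Thm:BT}
Let $p$ be large with respect to~$n$. Let $F$ be a $p$-special field of characteristic different from~$p$, and let $E/F$ be an extension of degree~$p^e$. In weights at most~$n$, the complex
\[
A(E)\otimes_{\Lambda^\bullet A_1(F)}k
\]
is in degrees $\le e+1$.
\end{Thm}

\begin{proof}
The statement depends only on the Galois groups. Every absolute Galois group is that of a field of characteristic zero, because the Galois group of a henselian field splits over that of its residue field~\cite{KPR86}. So we may assume that $F$ has characteristic zero. By~\eqref{eq:cells} and Proposition~\ref{Prop:special}, it suffices to show that $A(E)\otimes_{A(F)}k$ is in degrees~$\le e$. The extension is a tower of extensions of degree~$p$. By~\eqref{eq:cells} again, we may assume that $e=1$, say $E=F(\theta)$.

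Let $X$ be the complement of all $F$-points in $\mathbb A^1_F$, and consider the map $A(X)\to A(E)$ given by $t\mapsto\theta$. Every element of~$E$ is the value at~$\theta$ of a polynomial of degree less than~$p$. The difference of two such polynomials is zero or invertible on~$X$. So every correlator over~$E$ lifts to~$X$, and $\cL(X)\to\cL(E)$ is onto by Proposition~\ref{Prop:special} for~$E$.

Both $L(A(X))$ and $L(A(E))$ are concentrated in degree one. Hence $L(A(E)\otimes_{A(X)}k)$ is in degree zero, and $A(E)\otimes_{A(X)}k$ is in degrees~$\le0$. We conclude by Lemma~\ref{Lem:line} and~\eqref{eq:cells}.
\end{proof}

We denote by $p_0(n)>\max(n,2)$ a bound beyond which Theorem~\ref{Thm:BT} holds.

\part{Artin-Tate motives}
\label{part:II}

\section{The logarithm motive}

Now $F$ is any field of characteristic different from~$p$, with absolute Galois group~$G$, and $R=\bbZ/p^r$.

\begin{Remind}
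Let $\cD(G)$ be the derived category of cohomological Mackey functors over~$R$. It is compactly generated by the permutation modules, and its tensor product is right exact for the standard t-structure. There is a colimit-preserving tensor functor $\epsilon\colon\cD(G)\to\DM(F;R)$ sending $R[G/G_E]$ to $\mot(E)$; see~\cite{BG23}. Its right adjoint~$\rho$ preserves colimits and satisfies the projection formula. The objects $N_j=\rho(R(j))$ form a graded algebra~$N$, and
\[
N_j(E)=\tau_{\le j}\,\mathrm R\Gamma(G_E,\mu_{p^r}^{\otimes j}).
\]
In particular $N_j$ is in degrees~$\le j$, and $N_j=0$ for $j<0$.
\end{Remind}

\begin{Cons}
The counit gives a map $\epsilon(N_1)(-1)\to\unit$. For $0\le c<p$, set
\[
\Log^c=\Sym^c\big(\cone(\epsilon(N_1)(-1)\to\unit)\big).
\]
There are maps $\unit=\Log^0\to\Log^1\to\cdots\to\Log^c$, with cones
\begin{equation}
\label{eq:grLog}
\Log^a/\Log^{a-1}\simeq\epsilon(\Sym^a(N_1[1]))(-a).
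\end{equation}
Note that $\Sym^a(N_1[1])$ is in degrees~$\le0$.
\end{Cons}

\begin{Thm}
\label{Thm:vanishing}
Let $E/F$ be a finite separable extension and let $i\ge2$.
\begin{enumerate}
\item[(a)] If $p>p_0(n)$, then $\Hm^i(E,\Log^n(j))=0$ for all $j\le n$.
\item[(b)] If $\cd_p(F)\le d$ with $d\ge1$, and $p>p_0(3d)$, then $\Hm^i(E,\Log^{2d}(j))=0$ for all $j\in\bbZ$.
\end{enumerate}
\end{Thm}

We need some modular representation theory. Let $R=k$ and let $\Gamma$ be a finite $p$-group. For $H\le\Gamma$, the Brauer quotient takes the $H$-fixed points of a permutation module modulo the transfers from proper subgroups. It extends to a right exact, colimit-preserving tensor functor $\Psi^H$ from $\cD(\Gamma)$ to complexes over~$k$; compare~\cite{BG25}.

\begin{Lem}
\label{Lem:brauer}
\begin{enumerate}
\item[(a)] A bounded above object $X\in\cD(\Gamma)$ is in degrees $\le c$ if all the $\Psi^H(X)$ are.
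\item[(b)] There is an object $S$ such that $\Psi^\Gamma(X)\simeq(X\otimes S)(\Gamma)$ for all~$X$. It is built, by sums, extensions and sequential colimits, from objects $k[\Gamma/H][e]$ with $[\Gamma:H]\le p^e$.
\end{enumerate}
\end{Lem}

\begin{proof}
For~(a), let $M$ be the top cohomology of~$X$, and let $H$ be minimal with $M(H)\ne0$. Then $\Psi^H(X)$ has cohomology $M(H)$ in the same degree.

For~(b), take for $S$ the Mackey functor with value $k$ at~$\Gamma$ and zero elsewhere. The formula holds on permutation modules, hence in general. For a maximal subgroup~$H$, let
\[
Q_H=(\cdots\to k[\Gamma/H]\to k[\Gamma/H]\to k)
\]
be the augmented periodic resolution, with $k$ in degree zero. It is contractible over~$H$. So $Q=\bigotimes_HQ_H$ vanishes on all proper subgroups. Its homology functors are thus sums of copies of~$S$, and $\Hm_0(Q)=S$. If $Y$ vanishes on proper subgroups, then $\mathrm{RHom}(Q,Y)=Y(\Gamma)$. Killing homology one degree at a time, we can therefore build $S$ from the $Q[e]$ with $e\ge0$. Finally, the stabilizers occurring in~$Q$ in homological degree~$e$ are intersections of at most~$e$ maximal subgroups.
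\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:vanishing}]
The complexes $\mathrm R\Gamma(E,\Log^c(j))$ are bounded above and commute with reduction modulo~$p$. By Nakayama's lemma we may assume $R=k$. The motive $\Log^c$ commutes with separable algebraic base change. By transfers and continuity, we may assume that $E=F$ is $p$-special.

(a) By~\eqref{eq:grLog}, we may assume $j\ge0$ and replace $\Log^n(j)$ by $\Log^j(j)$. The latter is the weight-$j$ part of $\Sym(k(1))\otimes_{\Sym(\epsilon N_1)}\unit$. Its image under~$\rho$ is $\Kos(N)_j$. So we must show that $\Kos(N)$ is in degrees~$\le1$. Here and below, the weights are at most~$n$.

For a finite quotient $\Gamma$ of~$G$, let $N^\Gamma$ be the graded algebra in $\cD(\Gamma)$ obtained by evaluating $N$ on the corresponding intermediate fields. Then $N$ is the filtered colimit of the inflations of the~$N^\Gamma$. The construction $\Kos$ commutes with filtered colimits and with colimit-preserving tensor functors. By Lemma~\ref{Lem:brauer}\,(a), it suffices to show that $\Kos(B)$ is in degrees~$\le1$ for $B=\Psi^H(N^\Gamma)$. Replacing $F$ by the fixed field of~$H$, we may assume $H=\Gamma$.

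We have a map of graded algebras $N(F)\to B$. By Lemma~\ref{Lem:brauer}\,(b), the $N(F)$-module~$B$ is built from modules $N(E')[e]$ with $[E':F]\le p^e$. The complex $N_1(F)$ is the sum of $A_1(F)[-1]$ and the line spanned by the Bott element. Hence
\[
N(E')\otimes_{\Sym(N_1(F))}k\simeq A(E')\otimes_{\Lambda^\bullet A_1(F)}k,
\]
which is in degrees $\le e+1$ by Theorem~\ref{Thm:BT}. The shift $[e]$ makes up exactly for this loss. So $B'=B\otimes_{\Sym(N_1(F))}k$ is in degrees~$\le1$.

Finally, $\Kos(B)\simeq B'\otimes_{\Sym(B'_1)}k$ has a filtration with graded pieces $B'\otimes\Sym^a(B'_1[1])$. These are in degrees~$\le1$.

(b) Suppose first that $j\ge3d$. For $X\in\cD(G)$ and $j'\ge d$, the motivic cohomology of $\epsilon(X)(j')$ agrees with the Galois cohomology of its \'etale realization. Indeed, this holds for permutation modules, and both sides commute with colimits since $\cd_p(F)$ is finite. By~\eqref{eq:grLog}, the same is true of $\Log^{2d}(j)$. But $\epsilon(N_1)\to k(1)$ becomes an isomorphism under \'etale realization. So the realization of $\Log^{2d}$ is zero, and all its cohomology in weight~$j$ vanishes.

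Suppose now that $j<3d$. The Mackey functor $\Hm^0\Sym^2(N_1[1])$ is the symmetric square of $E'\mapsto E'^\times/p$. By polarization, it is generated by the transfers of squares $u\cdot u$. As $p$ is odd, $u$ is the norm of $u^{1/p}$ from an extension in which $u$ becomes zero. So $u\cdot u=0$ by the projection formula; this is Tate's classical argument. Thus $\Sym^2(N_1[1])$ is in degrees~$\le-1$.

For $a<p$, the object $\Sym^a(N_1[1])$ is a summand of a tensor product of $\lfloor a/2\rfloor$ copies of $\Sym^2(N_1[1])$ and at most one copy of $N_1[1]$. So it is in degrees $\le-\lfloor a/2\rfloor$. For $2d<a\le3d$, it follows that $N_{j-a}\otimes\Sym^a(N_1[1])$ is in negative degrees. By~\eqref{eq:grLog},
\[
\Hm^i(F,\Log^{2d}(j))\cong\Hm^i(F,\Log^{3d}(j)),
\]
and this vanishes by~(a).
\end{proof}

\section{Artin-Tate motives as a derived category}

\begin{Remind}
\label{Rmd:pos}
We use three facts from~\cite{Pos11}; see \S\,3, \S\,9 and Appendices A and~D there. First, \'etale realization identifies $\cE=\cE(F;R)$ with the closure of the $\mot(E)(j)$ under extensions and summands. This is an equivalence of exact categories. Second, the inclusion of~$\cE$ extends to the functor $\mathrm{pos}$. Third, let $\cE'\subseteq\cE$ be closed under extensions. The maps $\Ext^i_{\cE'}(X,Y)\to\Hom(X,Y[i])$ are all bijective as soon as every morphism $X\to Y[i]$ with $i\ge1$ and $X,Y\in\cE'$ is \emph{effaceable}, that is, killed by an admissible epimorphism $X'\to X$ in~$\cE'$.

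The first fact is stated there for permutation modules split by a finite Galois extension. We have passed to the union and added direct summands.
\end{Remind}

\begin{Thm}
\label{Thm:equivalence}
Suppose that $p>p_0(n)$, or that $\cd_p(F)\le d$ with $d\ge1$ and $p>p_0(3d)$. Then $\Ext^i_{\cE_{[0,n]}}(X,Y)\cong\Hom(X,Y[i])$ for all $X,Y\in\cE_{[0,n]}$ and all~$i$. In the second case, $\mathrm{pos}$ is an equivalence.
\end{Thm}

\begin{proof}
Let $\Log$ denote $\Log^n$ in the first case and $\Log^{2d}$ in the second. We show by induction on $m\le n$ that every $f\colon X\to Y[i]$, with $i\ge1$ and $X,Y\in\cE_{[0,m]}$, is effaceable in $\cE_{[0,m]}$. For $m=0$ we have $f=0$. For $i=1$ we use the extension defined by~$f$. So let $m\ge1$ and $i\ge2$.

By Theorem~\ref{Thm:vanishing} and d\'evissage, $\Hom(X,Y\otimes\Log[i])=0$. Hence $f$ factors through $Z[i-1]$, where $Z=Y\otimes(\Log/\unit)$. By~\eqref{eq:grLog}, $Z$ is a finite extension of objects $\epsilon(D)(j)$, with $D$ in degrees $\le0$ and $j\le m-1$.

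There are no morphisms, in any degree, from an Artin motive twisted by~$j$ to one twisted by $j'<j$. So there is a triangle $Z'\to Z\to Z''$ in which $Z'$ collects the pieces with $j\ge0$ and $Z''$ those with $j<0$. For the same reason, the map $X\to Z[i-1]$ factors as
\[
X\to\bar X\xrightarrow{\ g\ }Z'[i-1]\to Z[i-1],
\]
where $\bar X\in\cE_{[0,m-1]}$ is the quotient of~$X$ by the last step of its filtration.

Consider the motives~$W$ such that every map from an object of $\cE_{[0,m-1]}$ to $W[s]$, with $s\ge1$, is effaceable in $\cE_{[0,m-1]}$. They form a class closed under extensions, suspension and filtered colimits. By induction it contains $\mot(E)(j)$ for $0\le j<m$. An object~$D$ in degrees $\le0$ is a filtered colimit of bounded complexes of finite permutation modules in degrees~$\le0$. So the class contains~$Z'$, and $g$ is killed by an admissible epimorphism onto~$\bar X$. Its pull-back to~$X$ kills~$f$. This proves the first assertion, by Reminder~\ref{Rmd:pos}.

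In the second case $n$ is arbitrary. After twisting, every morphism of positive degree between objects of~$\cE$ is therefore effaceable, and $\mathrm{pos}$ is fully faithful. Its source is idempotent-complete, since $\cE$ is~\cite{BS01}. Its image contains the generators of $\DATM(F;R)$. So it is an equivalence.
\end{proof}

This proves Theorem~\ref{Thm:range}, and Main Theorem~\ref{Thm:main} with $p(d)=p_0(3d)$.

\section{Applications}

\begin{Cor}
\label{Cor:fg}
Let $F$ have transcendence degree at most~$t$ over a prime field, an algebraically closed field, a real closed field or a local field. For every prime $p>p_0(3t+6)$ invertible in~$F$ and every $r\ge1$, we have
\[
\Db(\cE(F;\bbZ/p^r))\simeq\DATM(F;\bbZ/p^r).
\]
\end{Cor}

\begin{proof}
Since $p$ is odd, $\cd_p(F)\le t+2$.
\end{proof}

In particular, the truncation in the Beilinson--Lichtenbaum formula is produced by an elementary exact category. This answers Beilinson's question for Artin-Tate motives at these primes.

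\begin{Cor}
Under the hypotheses of Main Theorem~\ref{Thm:main}, let $\unit(j)\in\cE(F;\bbZ/p^r)$ be the module $\mu_{p^r}^{\otimes j}$ placed in filtration degree~$j$. Then
\[
\Ext^i_{\cE(F;\bbZ/p^r)}(\unit,\unit(j))\cong
\begin{cases}
\Hm^i(G,\mu_{p^r}^{\otimes j})&\text{if }i\le j,\\
0&\text{if }i>j.
\end{cases}
\]
\end{Cor}

\begin{proof}
By Theorem~\ref{Thm:equivalence}, the left-hand side is $\Hm^i(F,\bbZ/p^r(j))$.
\end{proof}

\end{document}
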